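# Killip–Simon problem beyond the Hilbert–Schmidt class

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Killip–Simon theorem, extended by Yuditskii to every finite system of intervals $E$, identifies the spectral measures of Jacobi matrices whose deviations from the isospectral torus of $E$ are square summable. It does not say how fast the sum of squares grows when it diverges. We determine this growth for an arbitrary spectral measure, including singular measures and measures with unbounded support. In the whole sublinear range, and up to a bounded change of $N$, the $N$-th partial sum is comparable with an explicit integral built from local masses and logarithmic capacities. In particular, we obtain a Killip–Simon theorem for each weight $n^{-s}$, $0<s\le1$.

## 1. Introduction

### 1.1. Main result

Let $\sigma$ be a probability measure on $\mathbb R$ with infinite support and finite moments. Its orthonormal polynomials satisfy
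$$xp_n=a_np_{n-1}+b_np_n+a_{n+1}p_{n+1},\qquad a_n>0 .$$
Let $J$ be the corresponding Jacobi matrix and $J_N$ its upper left $N\times N$ block. Fix a union $E$ of $g+1$ disjoint nondegenerate compact intervals, and put $d(x)=\operatorname{dist}(x,\partial E)$. A bounded $J$ belongs to $\mathrm{KS}(E)$ if $\sigma$ is supported on $E\cup\{x_k\}$, $x_k\notin E$, and
$$\int_E|\log\sigma'(x)|\sqrt{d(x)}\,dx+\sum_kd(x_k)^{3/2}<\infty.\tag{1.1}$$

*(1) Killip–Simon Theorem* [KS]. $J\in\mathrm{KS}([-2,2])$ if and only if $\sum((a_n-1)^2+b_n^2)<\infty$.

For general $E$ the free matrix is replaced by the isospectral torus
$$a_n^2=\mathcal A(\alpha-n\mu),\qquad b_n=\mathcal B(\alpha-n\mu),\qquad\alpha\in\mathbb T^g=\mathbb R^g/\mathbb Z^g.$$
Here $\mu\in\mathbb T^g$, and $\mathcal A>0$ and $\mathcal B$ are continuous functions given by theta function formulas, see [Y]. Spectra of periodic matrices with all gaps open were treated by Damanik, Killip and Simon [DKS]. The general result is the following.

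*(2) Yuditskii Theorem* [Y]. $J\in\mathrm{KS}(E)$ if and only if there are $\ell^2$ sequences $\epsilon_a,\epsilon_b,\epsilon_\alpha$, the last one $\mathbb R^g$-valued, such that
$$a_n^2=\mathcal A(\alpha_n)+\epsilon_a(n),\quad b_n=\mathcal B(\alpha_n)+\epsilon_b(n),\quad\alpha_n=\sum_{k=0}^n\epsilon_\alpha(k)-n\mu.\tag{1.2}$$

Just outside $\ell^2$ the absolutely continuous spectrum can disappear [KLS], so an extension cannot be stated in terms of $\sigma'$. Two kinds of results in this range are closest to ours.

*(3) Cesàro approach to the torus.* Suppose $J$ is bounded, has essential spectrum $E$, and $(a_1\cdots a_n)^{1/n}\to\operatorname{cap}E$. Then its shifts approach the torus in the Cesàro sense. This was conjectured by Simon [S1] and proved for all finite gap sets by Eichinger, Lukić and Young [ELY]. It is a sufficient condition and carries no rate.

*(4) The Szegő minimum problem.* On the unit circle, Borichev, Kononova and Sodin found rates for densities with regular deep zeros [BKS1] and for some singular measures [BKS2]; see also [G]. In [BKS2] they characterized superexponential decay of the Szegő minimum through capacities of unions of $n$ arcs that carry almost all the mass. Definition 1.2 uses such sets locally, in the opposite, subexponential regime.

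We first define the partial sums associated with (1.2).

**Definition 1.1.** Let $G(t)=t-1-\log t$. For a sequence $\alpha=(\alpha_n)$ in $\mathbb T^g$ put $e_0(\alpha)=(b_0-\mathcal B(\alpha_0))^2$ and
$$e_n(\alpha)=\|\alpha_n-\alpha_{n-1}+\mu\|^2+G\big(a_n^2/\mathcal A(\alpha_n)\big)+(b_n-\mathcal B(\alpha_n))^2,\quad n\ge1.$$
Set $D_N=D(J_N)=\min_\alpha\sum_{n<N}e_n(\alpha)$.

If $a_n$ stays between two positive constants, the middle term is comparable with $\epsilon_a(n)^2$. For $E=[-2,2]$ we have $e_n=G(a_n^2)+b_n^2$. In this notation Theorem (2) says that (1.1) holds exactly when $D_N$ is bounded.

On the spectral side, let $I(x,\ell)$ be the closed interval with centre $x$ and length $\ell$, and put
$$\rho=\max\{\sqrt d,d\},\qquad\gamma(t)=\log(1+\sqrt t).$$

**Definition 1.2.** For a compact interval $I$ let $\kappa_0(I)=\sigma(I)/|I|$ and
$$\kappa_k(I)=\inf_F\Big\{\Big(\frac{\operatorname{cap}F}{|I|}\Big)^k+\frac{\sigma(I\setminus F)}{|I|}\Big\},\qquad k\ge1,$$
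where $F$ runs over unions of at most $k$ compact intervals or points. Write $d=d(x)$.

- For $x\in E$, let $h_N(x)$ be the largest integer $1\le k\le N\sqrt d$ with $\kappa_k\big(I(x,k\sqrt d/N)\big)<5^{-k}$, or $0$ if there is none.
- For $x\notin E$, let $h_N(x)$ be the least integer $k\ge0$ with $\kappa_k(I(x,d))<e^{-N\gamma(d)}$.

Finally,
$$Q_N=\int_{\mathbb R}h_N(x)\rho(x)\,dx .$$

Informally, on $E$ the function $h_N$ replaces $\log^+(1/\sigma')$. Off $E$ it counts the nearby points of the spectrum that polynomials of degree $N$ can detect. Thus $Q_N$ combines the two terms of (1.1).

**Theorem 1.3.** *There are an integer $A$ and a constant $C$, depending only on $E$, such that for every $\sigma$ and every $N\ge1$*
$$\min\{N,Q_N\}\le C(1+D_{AN}),\qquad\min\{N,D_N\}\le C(1+Q_{AN}).$$

**Corollary 1.4.**

(a) *Let $0<s\le1$. Then $\sum_{n\ge1}n^{-s}e_n(\alpha)<\infty$ for some $\alpha$ if and only if*
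$$\sum_{N\ge1}N^{-1-s}Q_N<\infty.$$
*When $0<\inf a_n\le\sup a_n<\infty$, this characterizes the matrices (1.2) with $\epsilon_a,\epsilon_b,\epsilon_\alpha\in\ell^2(n^{-s})$.*

(b) *Let $\varphi\ge1$ be nondecreasing, with $\varphi(2N)=O(\varphi(N))$ and $\varphi(N)=o(N)$. Then $D_N=O(\varphi(N))$ if and only if $Q_N=O(\varphi(N))$.*

(c) *$D_N=o(N)$ if and only if $Q_N=o(N)$.*

For logarithmic growth, which includes deviations of size $n^{-1/2}$, capacities are not needed.

**Corollary 1.5.** *Let $\sigma$ be supported on $E\cup\{x_k\}$ with $\sum d(x_k)^{3/2}<\infty$, and let $p>0$. Then $D_N=O(\log^pN)$ if and only if*
$$B_N:=\int_E\log^+\frac1{N\sigma(I(x,1/N))}\,\sqrt{d(x)}\,dx=O(\log^pN).$$

**Remark 1.6.** The class $\mathrm{KS}(E)$ is the case $\varphi=1$ of (b). Theorem (2) is used in the proof and is not reproved. To our knowledge the results for unbounded $D_N$ are new even for $E=[-2,2]$.

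**Remark 1.7.** The truncation at $N$ and the restriction $s\le1$ mark the limit of the problem. Every bounded $J$ with $\inf a_n>0$ has $D_N=O(N)$, whatever its spectrum. Section 6.2 shows that pure point measures realize every rate $N^s$, $0<s<1$, and that the logarithm in $G$ cannot be dropped.

### 1.2. Ideas of the method and plan of the paper

We compare both $D_N$ and $Q_N$ with an intermediate functional $S_N$. It measures the size of $p_N$ on $E$ and the zeros of $p_N$ off $E$.

The first observation (Section 2) is that $S_N$ and $D_N$ are almost additive when finite Jacobi matrices are joined. A gliding hump argument then turns the qualitative Theorem (2) into a linear two-sided estimate.

The second (Section 3) is that $\kappa_k(I)$ is small when some polynomial of degree $O(k)$ is small in $L^2(\sigma|_I)$, and conversely. In Section 4 we extend these local polynomials to test polynomials of degree $O(N)$, which bounds $Q_N$.

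The third (Section 5) is that a suitably selected peak of $\log|p_N|$ forces $h_{AN}$ to be large nearby, and that these peaks control the whole logarithmic integral. Section 6 completes the proofs.

### 1.3. Notation and standard facts

Positive constants $c,C$ depend only on $E$ unless stated otherwise. We write $\rho(Y)=\int_Y\rho\,dx$, and $E_t$ for the closed $t$-neighbourhood of $E$. Norms of polynomials are taken in $L^2(\sigma)$, and $T_m$ is the Chebyshev polynomial.

The function $h_N$ is Borel, since $\kappa_k(I)$ is upper semicontinuous in the endpoints of $I$. Taking $F=I$ gives $h_N\le1+N\gamma(d)$ off $E$. Finiteness of the moments gives $h_N(x)=0$ for large $|x|$. Hence $Q_N<\infty$.

We use the following facts.

- The Gauss quadrature measure $\sigma_N$, carried by the zeros of $p_N$, has the same moments as $\sigma$ up to order $2N-1$. The density
$$w_N=\frac1{\pi(p_{N-1}^2+a_N^2p_N^2)}$$
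has the same moments as $\sigma$ up to order $2N-2$ [S2, Theorem 2.1].
- For compact $F\subset\mathbb R$ one has $|F|\le4\operatorname{cap}F$, with equality for intervals. For monic $P$ of degree $n$, $\operatorname{cap}\{z:|P(z)|\le\varepsilon\}=\varepsilon^{1/n}$ [R].
- For a finite measure $\nu$, both its Cauchy transform and the maximal function $\nu^*(x)=\sup_\ell|\nu|(I(x,\ell))/\ell$ exceed $t$ in modulus on a set of length at most $C\|\nu\|/t$.
- *Covering principle* (Besicovitch). Let $Y,Z\subset E$. If every point of $Y$ is the centre of an interval $I$ with $\rho(I\cap Z)\ge c\rho(I\cap E)$, then $\rho(Y)\le C\rho(Z)$.

## 2. The Killip–Simon functional on finite matrices

### 2.1. The functional

Let $\Phi=d\rho$ off $E$ and $\Phi=0$ on $E$. For an $N\times N$ Jacobi matrix $X$ put $\chi_X(x)=\det(x-X)/(a_1\cdots a_{N-1})$ and
$$S(X)=\int_E\log^+|\chi_X|\,\rho\,dx+\operatorname{tr}\Phi(X),\qquad S_N=S(J_N).$$
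Note that $\chi_{J_N}=a_Np_N$. Define $\mathcal H(X)$ in the same way with $\log$ in place of $\log^+$. Functionals of this type appear in [NPVY, GNR].

The functions $1/\chi_X$ and $p_{N-1}/(a_Np_N)$ are resolvent entries, hence Cauchy transforms of measures of variation at most one. The weak type bound gives
$$S-C\le\mathcal H\le S,\qquad\int_E\log^+(1/w_N)\,\rho\,dx\le2S_N+C.\tag{2.1}$$
Factoring the determinant gives
$$\mathcal H(X)=\operatorname{tr}V(X)-\rho(E)\sum_{n=1}^{N-1}\log a_n,\qquad V(x)=\Phi(x)+\int_E\log|x-y|\,\rho(y)\,dy.\tag{2.2}$$
The function $\rho1_E$ is Hölder continuous, so its Hilbert transform is bounded. Therefore $V(x)-x^2$ is Lipschitz on $\mathbb R$.

**Proposition 2.1.** *For all finite Jacobi matrices, $1+S(X)\asymp1+D(X)$.*

We begin with the qualitative version.

**Lemma 2.2.** *A bounded $J$ belongs to $\mathrm{KS}(E)$ if and only if $\sup S_N<\infty$.*

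*Proof.* Assume (1.1). The integral in $S_N$ is bounded because $\log^+p_N^2\le\log^+(1/\sigma')+p_N^2\sigma'$. Split $\mathbb R\setminus E$ into $2g+2$ intervals on which $\Phi$ is monotone. Consecutive zeros of $p_N$ are separated by a point of $\operatorname{supp}\sigma$, so
$$\operatorname{tr}\Phi(J_N)\le\sum\Phi(x_k)+(2g+2)\max_{|x|\le\|J\|}\Phi(x).$$

Conversely, let $S_N$ be bounded. Each point of $\operatorname{supp}\sigma$ is a limit of zeros of $p_N$, which bounds the sum in (1.1). Also $w_N\,dx\to\sigma$ weakly, and $\nu\mapsto\int_E\log\nu'\,\rho\,dx$ is weakly upper semicontinuous [KS, Section 5]. By (2.1) the integral in (1.1) is finite. ∎

### 2.2. A uniform boundedness principle

Consider nonempty finite words in a compact metric alphabet. A function $\Psi$ on words is *almost additive* if it is bounded on one-letter words and
$$\beta(u,v)=\Psi(uv)-\Psi(u)-\Psi(v)$$
is bounded. Write $u\sim_lu'$ if both words have length at least $l$ and their last $l$ letters are, one by one, within $1/l$. We say that $\Psi$ has *fading memory* if
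$$\sup\{|\beta(u,v)-\beta(u',v)|:\ u\sim_lu',\ v\text{ arbitrary}\}\to0\qquad(l\to\infty).$$

**Lemma 2.3.** *Let $\Psi,\Theta$ be almost additive, and let $\Psi$ be bounded below and have fading memory. Suppose that, along the initial segments of any infinite word, $\Theta$ is bounded above whenever $\Psi$ is. Then $\Theta/(1+|\Psi|)$ is bounded above.*

*Proof.* Let $C_0\ge1$ serve for all the bounds in the hypotheses, and suppose the conclusion fails.

Fix $l$ and a word $w$. Cut $w$ from the left into shortest pieces with $\Theta\ge2C_0l$, leaving a remainder. Each piece has length at least $l$ and satisfies $\Theta\le2C_0(l+1)$. If there are $r$ pieces, then $\Theta(w)\le(r+1)C_0(2l+3)$.

On initial segments of $w$ we have $-C_0\le\Psi\le\Psi(w)+2C_0$. By assumption we can make $r/(1+|\Psi(w)|)$ as large as we like. By compactness and the pigeonhole principle, two initial segments ending at cuts, say $u_l$ and $u_lv_l$, then satisfy
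$$u_l\sim_lv_l,\qquad|\Psi(u_lv_l)-\Psi(u_l)|\le1/l,\qquad\Theta(v_l)\ge2C_0.$$

Read from right to left, a subsequence of the $u_l$ converges letter by letter, and the corresponding $v_l$ have the same limit. After thinning and renumbering, fading memory gives, for $W_k=v_1\cdots v_k$,
$$|\Psi(u_kv_k)-\Psi(u_k)|\le2^{-k},\qquad|\beta(W_{k-1},v_k)-\beta(u_k,v_k)|\le2^{-k}.$$
Hence $|\Psi(W_k)-\Psi(W_{k-1})|\le2^{1-k}$, and $\Psi$ is bounded on all initial segments of $v_1v_2\cdots$. But $\Theta(W_k)\ge\Theta(W_{k-1})+C_0$, a contradiction. ∎

*Proof of Proposition 2.1.* First restrict the letters $(a_n,b_n)$ to $[1/K,K]\times[-K,K]$. A word defines a Jacobi matrix. Its first $a$ is ignored, and becomes the coupling when another word is placed in front.

Both $D$ and $\mathcal H$ are almost additive. For $D$ this is immediate. For $\mathcal H$, switching on the coupling changes the eigenvalue counting function by at most one, so it changes $\operatorname{tr}V$ by at most $\int_{-3K}^{3K}|V'|$.

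For a polynomial in place of $V$, this change depends continuously on finitely many letters next to the junction. Approximating $V'$ in $L^1[-3K,3K]$ by polynomials, we see that $\mathcal H$ has fading memory.

By Theorem (2), Lemma 2.2 and (2.1), Lemma 2.3 applies with $\Psi=\mathcal H$ and $\Theta=D$. Thus $D\le C_K(1+S)$. Next add $\alpha_n$ to each letter and take $\Psi=\sum e_n(\alpha)$, $\Theta=\mathcal H$. The lemma applies again, and minimizing over $\alpha$ gives $S\le C_K(1+D)$.

For general $X$, form $X'$ by moving each $a_n$ and $b_n$ to the nearest point of $[1/K,K]$ and $[-K,K]$ respectively. Put
$$Z=\sum(a_n^2-K^2)_++\sum(b_n^2-K^2)_++\sum\log^+\frac1{Ka_n}.$$
The trace norm of $X-X'$ is at most $2Z/K$. By Lidskii's inequality, $\operatorname{tr}(V(X)-X^2)$ changes by at most $CZ/K$. The rest of (2.2) equals $\sum b_n^2+\sum(2a_n^2-\rho(E)\log a_n)$. So for a large $K=K(E)$ we have $\mathcal H(X)-\mathcal H(X')\asymp Z$.

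Comparing the terms $e_n(\alpha)$, uniformly in $\alpha$, gives likewise $D(X)-D(X')\asymp Z$. The proposition for $X$ now follows from the one for $X'$. ∎

## 3. Capacity and polynomials

Call $P(y)=\prod_i\big((y-y_i)/|I|\big)$, with real $y_i$, an *$I$-monic* polynomial. The empty product is allowed. The next lemma is a real line version of the capacity estimates in [BKS2]. In particular, the idea of placing zeros at the endpoints of pieces of small equilibrium measure is found there.

**Lemma 3.1.** *Let $0<\varepsilon<1$ and $k\ge0$.*

(a) *If $P$ is $I$-monic of degree at most $k$, then $\kappa_k(I)\le\varepsilon+\varepsilon^{-2}|I|^{-1}\int_IP^2d\sigma$.*

(b) *If $\kappa_k(I)<\varepsilon$, there is an $I$-monic $P$ of degree at most $4k$, with zeros in $I$, such that $\int_IP^2d\sigma\le\varepsilon(|I|+256^k\sigma(I))$.*

*Proof.* For (a) take $F=\{y\in\mathbb R:|P(y)|\le\varepsilon\}$.

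In (b) we may assume $k\ge1$ and $|I|=1$. Choose an admissible $F\subset I$ with $(\operatorname{cap}F)^k<\varepsilon$ and $\sigma(I\setminus F)<\varepsilon$. After a small enlargement, $F$ is nonempty and has no isolated points. Let $\omega$ be its equilibrium measure.

Cut $F$ into at most $2k$ intervals $\Delta$ with $\omega(\Delta)\le1/k$. Let $P_\Delta$ be the monic quadratic vanishing at the ends of $\Delta$, and let $P=\prod P_\Delta$. For $y\in I\setminus\Delta$,
$$\log|P_\Delta(y)|\le\log\operatorname{dist}(y,\Delta)\le k\int_\Delta\log|y-t|\,d\omega(t).$$
Fix a piece $\Delta_0$ and let $\nu$ be its arcsine measure. Then
$$\int\log|P_{\Delta_0}|\,d\nu=2\log\frac{|\Delta_0|}4\le k\int\!\!\int_{\Delta_0}\log|y-t|\,d\omega(t)\,d\nu(y).$$
Summing over the pieces gives $\int\log|P|\,d\nu\le k\log\operatorname{cap}F$.

For real $t$, the explicit potential of $\nu$ shows that $\max_{y\in\Delta_0}|y-t|\le4\exp\int\log|y-t|\,d\nu(y)$. Hence $|P|\le4^{4k}\varepsilon$ on $F$. Since $|P|\le1$ on $I$, (b) follows. ∎

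On a subinterval, the number $1/5$ can be replaced by any smaller one.

**Lemma 3.2.** *For $0<\tau<1$ there are $c_1\in(0,1/2]$ and $k_0$, depending on $\tau$, with the following property. If $k\ge k_0$ and $\kappa_k(I)<5^{-k}$, then $\kappa_j(I')<\tau^j$ for some interval $I'\subset I$ of length $c_1|I|$ and some integer $j\in[c_1k,k]$.*

*Proof.* Let $|I|=1$, and take $F\subset I$ with at most $k$ components, $\operatorname{cap}F<1/5$ and $\sigma(I\setminus F)<5^{-k}$. Fix an integer $r\ge2$ with $5^{-r}\le\tau/4$, and put $\varepsilon=\tau/(2r)$. Divide $I$ into $m$ equal parts $I_i$.

We claim that for a large $m=m(\tau)$ some part has $\operatorname{cap}(F\cap I_i)\le\varepsilon/m$. Otherwise, average the equilibrium measures of the sets $F\cap I_i$. The mutual energy of two probability measures is at most the mean of their energies. So the average has logarithmic energy at most
$$\frac3m\log\frac m\varepsilon+\frac1{m^2}\sum_{|i-i'|\ge2}\log\frac m{|i-i'|-1}.$$
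This tends to $3/2<\log5$, contradicting $\operatorname{cap}F<1/5$.

Divide the part just found into $r$ equal intervals. One of them, $I'$, meets at most $j=\lfloor k/r\rfloor+1$ components of $F$. For large $k$,
$$\kappa_j(I')\le(\tau/2)^j+rm5^{-k}\le(\tau/2)^j+rm5^r(\tau/4)^j<\tau^j.$$
Take $c_1=1/(rm)$. ∎

## 4. From the functional to the measure

Let $n_M(t)$ be the number of zeros of $p_M$ outside $E_t$. Then $n_M(t)\le S_Mt^{-3/2}$.

### 4.1. Inside the bands

**Lemma 4.1.** *There are $\tau,c,C>0$ with the following property. Let $x\in E$, $0<\ell\le d=d(x)$, $I=I(x,\ell)$ and $j\ge1$. Suppose that*
$$\kappa_j(I)<\tau^j,\quad n_M(d)\le\frac{jd}\ell,\quad M\ge\frac{Cj\sqrt d}\ell,\quad\int\frac{\ell\,(\sigma+\sigma_M)(dy)}{\ell^2+(y-x)^2}\le2^j .$$
*Then $w_M\le2^{-j}$ on a subset of $I$ of length at least $c\ell$.*

*Proof.* *Step 1: auxiliary polynomials.* Let $r$ be half the length of the shortest gap, with $r=1$ if $g=0$. Let $u=\pm(y-x)$ increase towards the nearest edge. Put $m_0=\lceil d^{-1/2}\rceil$, $\theta=\pi/(2m_0)$ and
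$$\phi(y)=\cos\theta+\varepsilon_0u(r-u).$$
No point of $E_d$ has $2d<u<r$, so $u(r-u)\le2rd$ on $E_d$. Since $1-\cos\theta\asymp d$, we can fix $\varepsilon_0=\varepsilon_0(E)$ with $2\varepsilon_0rd\le1-\cos\theta$ and $\varepsilon_0|u(r-u)|\le1/2$ on $E_d$. Then $|\phi|\le1$ on $E_d$.

For an odd multiple $m$ of $m_0$, the polynomial $f_m=T_m\circ\phi$ vanishes at $x$. For $|y-x|\le d/2$ write $\phi=\cos\vartheta$. There $\sin\vartheta\asymp\sqrt d$ and $|f_m|=|\sin m(\vartheta-\theta)|$. Also $|\phi'|\le C$, and $|\phi'|\ge c$ when $|u|\le r/4$. Hence
$$|f_m(y)|\le\frac{Cm|y-x|}{\sqrt d}\ \text{ for }|y-x|\le\frac d2,\qquad|f_m(y)|\ge\frac{cm|y-x|}{\sqrt d}\ \text{ for }|y-x|\le\frac{c\sqrt d}m.\tag{4.1}$$

Let $\Lambda$ be a large number. Until it is fixed, constants do not depend on it. Put $\tau=(2\Lambda)^{-12}$ and $t=(y-x)/\ell$. Choose $m$ with $\lambda:=m\ell/\sqrt d\in[\Lambda,2\Lambda]$. The polynomial $L=f_m/(\lambda t)$ satisfies
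$$|L|\le C\text{ on }I,\qquad|L|\ge c\text{ on }U=\{|t|\le c/\lambda\},\qquad|L|\le\frac1{\lambda|t|}\text{ where }|\phi|\le1.$$

Let
$$B=\prod_\xi\big(1-f_{m_0}^2/f_{m_0}(\xi)^2\big),$$
where $\xi$ runs over the zeros of $p_M$ with $|\phi(\xi)|>1$. There are at most $n_M(d)$ of them. The polynomial $B$ vanishes at these zeros, and $0\le B\le1$ where $|\phi|\le1$. On $U$, (4.1) gives $|f_{m_0}|\le\ell/(2d)$, so $B\ge e^{-n_M(d)\ell/d}\ge e^{-j}$ there.

*Step 2: the test polynomial.* Take $P$ from Lemma 3.1(b), with $\varepsilon=\tau^j$, and set $q=PBL^{6j}$. Its degree is at most $C\Lambda j\sqrt d/\ell$. We choose the constant in the hypothesis on $M$ so that $\deg q\le M-2$.

We have $\tfrac12-4t^21_{\{|t|\ge1/4\}}\le1-4t^2\le1_I$. Multiply by $q^2$ and use Gauss quadrature to get
$$\tfrac12\|q\|^2\le\int_Iq^2d\sigma+4\int_{|t|\ge1/4}t^2q^2d\sigma_M.$$
The last hypothesis gives $\sigma(I)\le C2^j\ell$, so the first integral is at most $C^j\tau^j\ell$.

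For $|t|\ge1/4$ we have $|P|\le(4|t|)^{4j}$. So at the zeros of $p_M$ in this range, $t^2q^2\le C^j\lambda^{-12j}/(1+t^2)$. Using the last hypothesis again,
$$\int q^2w_M\,dy=\|q\|^2\le C^j\lambda^{-12j}\ell.$$

By the capacity facts of Section 1.3, $|P|\ge(c/\lambda)^{4j}$ on at least half of $U$. On that set $q^2\ge c^j\lambda^{-8j}$, so the mean of $w_M$ over it is at most $(C\Lambda^{-3})^j$. Fix $\Lambda$ so that this is at most $4^{-j}$, and apply Markov's inequality. ∎

### 4.2. Outside the bands

**Lemma 4.2.** *There is $C$ such that, if $M\ge CN$, $S_M\le N$, $x\notin E$ and $d=d(x)$ satisfies $d^2\ge(1+S_M)/N$, then $h_N(x)\le n_M(d/4)$.*

*Proof.* Put $I=I(x,d)$, $\gamma=\gamma(d)$ and $\delta=\min\{d,1\}/8$. We first find a polynomial $L$ of degree at most $C\delta^{-1/2}$ with
$$|L|\ge1\text{ on }I,\qquad(1+|y-x|/d)\,|L(y)|\le e^{-1-\gamma}\text{ on }E_\delta.\tag{4.2}$$
Let $y_0$ be the edge nearest to $x$. If $d$ exceeds a large constant $d_1$, take $L=2(y-y_0)/d$.

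Let $d\le d_1$. In the component of $\mathbb R\setminus E$ containing $x$, take $y_1$ at distance $d/4$ from $y_0$. Take $y_2$ at distance $d/4$ from the other end, or at distance $2d_1$ from $y_0$ if the component is unbounded. For small $\varepsilon_0=\varepsilon_0(E)$, the function $\phi=1+\varepsilon_0(y-y_1)(y_2-y)$ satisfies $|\phi|\le1$ on $E_\delta$ and $\phi-1\ge c|y-y_1|$ on $I$. Put
$$L=\frac{T_m(\phi)-1}{cm^2(y-y_1)}.$$
Since $T_m(s)-1\ge m^2(s-1)$ for $s\ge1$, we have $|L|\ge1$ on $I$. On $E_\delta$ we have $d+|y-x|\le15|y-y_1|$, so $(1+|y-x|/d)|L|\le C/(m^2d)$. A suitable $m\asymp d^{-1/2}$ gives (4.2).

By hypothesis, $n:=n_M(\delta)\le64N\sqrt\delta$. Let $j=\lceil KN\sqrt\delta\rceil$ with a large constant $K\ge64$, and set
$$q(y)=L(y)^j\prod_{p_M(\xi)=0,\ \xi\notin E_\delta}\frac{y-\xi}{d+|x-\xi|}.$$
Its degree is at most $CKN$, which we may assume is less than $M$. Quadrature and (4.2) give $\|q\|\le e^{-j(1+\gamma)}\le e^{-cKN\gamma}$.

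Let $y\in I$. A factor with $\xi\in E_{d/4}$ has modulus at least $1/7$. Any other factor has modulus at least $\frac23|y-\xi'|/d$, where $\xi'$ is the point of $I$ nearest to $\xi$. So $|q|\ge7^{-n}|P|$ on $I$, for an $I$-monic $P$ of degree $k=n_M(d/4)$. Lemma 3.1(a) yields
$$\kappa_k(I)\le\tfrac12e^{-N\gamma}+4e^{2N\gamma}d^{-1}49^ne^{-2cKN\gamma}.$$
Here $n\le CN\gamma$, $d^{-1}\le\sqrt N$ and $N\gamma\ge N^{3/4}/2$. For large $K$ the right side is less than $e^{-N\gamma}$. ∎

**Proposition 4.3.** *For every sufficiently large integer $A$, $\min\{N,Q_N\}\le C(1+S_{AN})$.*

*Proof.* Put $M=AN$. We may assume $S_M\le N$. Since $h_N\le1+N\sqrt d$, the set where $d^2<6(1+S_M)/N$ contributes at most $C(1+S_M)$ to $Q_N$. Discard it. By Lemma 4.2 the rest of $\mathbb R\setminus E$ contributes at most
$$\int_{\mathbb R\setminus E}n_M(d/4)\,\rho\,dx\le C\operatorname{tr}\Phi(J_M).$$

Take $\tau$ from Lemma 4.1, and then $c_1,k_0$ from Lemma 3.2. Let $x_0\in E$ be a remaining point with $k=h_N(x_0)\ge k_0$. Put $d_0=d(x_0)$ and $I_0=I(x_0,k\sqrt{d_0}/N)$. Lemma 3.2 gives an interval $I(x,\ell)\subset I_0$ and an integer $j$.

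We check the remaining hypotheses of Lemma 4.1. For $d=d(x)\in[d_0/2,3d_0/2]$,
$$n_M(d)\le S_M(d_0/2)^{-3/2}\le\tfrac12N\sqrt{d_0}\le jd/\ell,\qquad j\sqrt d/\ell\le2N/c_1.$$
The Poisson integral in that lemma is at most $C\nu^*(x_0)$, where $\nu=\sigma+\sigma_M$. So either $\nu^*(x_0)\ge c2^{c_1k}$, or $w_M\le2^{-c_1k}$ on a fixed proportion of $I_0$.

By the covering principle, for $t\ge k_0$ the remaining points of $E$ with $h_N\ge t$ have $\rho$-measure at most
$$C2^{-c_1t}+C\rho\{x\in E:w_M(x)\le2^{-c_1t}\}.$$
Integrate in $t$ and use (2.1). ∎

## 5. From the measure to the functional

In this section $A$ is a sufficiently large integer. Only constants with the subscript $A$ depend on it.

### 5.1. Peaks of a polynomial

**Lemma 5.1.** *Let $f$ be a polynomial with $|f(0)|=e^H>1$ and $|f|\le e^{C_0H}$ in the unit disc. Let $0<\eta\le\eta_0(C_0)$, and let $\xi_1,\dots,\xi_n$ be the zeros of $f$ in $|z|<2\eta$. Then*
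$$n\le\frac{C_0H}{\log(1/(2\eta))},\qquad|f(y)|\ge e^{H/2}\prod_{i=1}^n\frac{|y-\xi_i|}{2\eta}\quad\text{for }|y|\le\eta.$$

*Proof.* Jensen's formula gives $\sum\log^+(1/|\xi|)\le C_0H$, the sum being over all zeros. This bounds $n$.

Write $f=f_0\prod_{|\xi|\le1/2}(1-z/\xi)$. By the maximum principle $|f_0|\le e^{C_0H}$ in the unit disc. Since $f_0$ has no zeros in $|z|<1/2$, Harnack's inequality gives $\log|f_0(y)|\ge H-C\eta C_0H$.

For $2\eta\le|\xi|\le1/2$ and $\eta\le1/8$,
$$\log|1-y/\xi|\ge-\frac{2\eta}{|\xi|}\ge-\frac{\log(1/|\xi|)}{\log(1/(2\eta))}.$$
For small $\eta$ the total loss from $f_0$ and these factors is at most $H/2$. The remaining factors have modulus at least $|y-\xi_i|/(2\eta)$. ∎

**Lemma 5.2.** *Let $f$ be a real polynomial of degree at most $N$ with only real zeros. If $\|f\|\le1$ and $|f|\le e^N$ on $E$, then*
$$\int_E\log^+|f|\,\rho\,dx+N^{-3}\max_E(\log^+|f|)^4\le C_A(1+Q_{AN}).$$

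*Proof.* Put $\nu=f^2\sigma$ and $\psi=h_{AN}+\log^+\nu^*$. Then $\int_E\psi\rho\,dx\le Q_{AN}+C$.

Work on one band, parametrized by an affine function $x(\theta)$ of $\cos\theta$, $0\le\theta\le\pi$. Then $\sqrt d\asymp\sin\theta$. Let $v(\theta)=\log^+|f(x(\theta))|$, and let $U(\theta_0,r)$ be the part of the band where $|\theta-\theta_0|\le r$. We have
$$\rho(U(\theta_0,r))\asymp r(r+\sin\theta_0)^2\qquad(r\le1),\tag{5.1}$$
and the upper bound holds for all $r$.

Call $\theta_0$ a *peak* of height $H=v(\theta_0)\ge40$ if no $\theta\in[0,\pi]$ satisfies
$$v(\theta)\ge2H\quad\text{and}\quad N|\theta-\theta_0|\le v(\theta)^{5/4}H^{-1/4}.\tag{5.2}$$

*Step 1: one peak.* We show that at a peak, with $r=H/N\le1$,
$$\rho\big(U(\theta_0,r)\cap\{\psi\ge H/40\}\big)\ge c_A\,\rho(U(\theta_0,r)).\tag{5.3}$$

By definition, $v(\theta)\le2H+H(|\theta-\theta_0|/r)^{4/5}$ on $[0,\pi]$. By evenness and periodicity this holds on $\mathbb R$. For complex $\theta$, the function $\log|f(x(\theta))|$ is at most $N|\operatorname{Im}\theta|$ plus the Poisson integral of $v$. So it is at most $C_0H$ for $|\theta-\theta_0|\le r$, with an absolute constant $C_0$.

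Put $x_0=x(\theta_0)$ and $d_0=d(x_0)$. In the strip $0\le\operatorname{Re}\theta\le\pi$,
$$|\cos\theta-\cos\theta_0|\ge c|\theta-\theta_0|\,(|\theta-\theta_0|+\sin\theta_0).$$
Hence $|f|\le e^{C_0H}$ in the disc with centre $x_0$ and radius $\ell=cr(r+\sqrt{d_0})$.

Let $r'=r/A$ and $\lambda=r'(r'+\sqrt{d_0})$. Apply Lemma 5.1 in this disc with $\eta=\lambda/\ell\le C/A$. For large $A$, the number $n$ of zeros in that lemma satisfies $n\le H/40$, and so $240^n\le e^{H/4}$.

Let $Y$ be the interval of points at distance between $\lambda/4$ and $\lambda/2$ from $x_0$, in the direction of the centre of the band. For large $A$ we have $Y\subset U(\theta_0,r)$ and
$$\tfrac13(r'+\sqrt{d_0})\le\sqrt{d(x)}\le r'+\sqrt{d_0},\qquad x\in Y.$$
In particular $\rho(Y)\ge c_A\rho(U(\theta_0,r))$.

Fix $x\in Y$, and put $k=\lfloor H/20\rfloor$ and $I=I\big(x,k\sqrt{d(x)}/(AN)\big)$. Then $n\le k\le AN\sqrt{d(x)}$ and $\lambda/120\le|I|\le\lambda/20$. Let $P$ be the $I$-monic polynomial with the $n$ zeros above. On $I$,
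$$|f|\ge e^{H/2}240^{-n}|P|\ge e^{H/4}|P|.$$
By Lemma 3.1(a),
$$\kappa_k(I)\le\tfrac125^{-k}+4\cdot25^ke^{-H/2}\nu^*(x).$$
Since $125^k\le e^{H/4}$, either $\nu^*(x)\ge e^{H/4}/8$ or $h_{AN}(x)\ge k$. In both cases $\psi(x)\ge H/40$. This proves (5.3).

*Step 2: summation.* Let $v(\theta)\ge t\ge40$. If $\theta$ is not a peak, move to a point given by (5.2), and repeat. The height at least doubles at each move. So we arrive at a peak of some height $H\ge t$, at distance at most $2(H/N)(H/t)^{1/4}$ from $\theta$.

Among the peaks with $2^it\le H<2^{i+1}t$, choose a maximal family with mutual distances greater than $2^{i+2}t/N$. Its sets $U(\theta_0,H/N)$ are disjoint. After their radii are multiplied by $C2^{i/4}$, they cover all starting points that lead to this range of heights. By (5.1) and (5.3), on the band,
$$\rho\{v\ge t\}\le C_A\sum_{i\ge0}2^{3i/4}\rho\{\psi\ge2^it/40\}.$$
Integration in $t$ gives $\int v\rho\,dx\le C+C_A\sum_i2^{-i/4}\int_E\psi\rho\,dx$.

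Finally, if $H=\max v\ge40$, the maximum point is a peak. Then (5.1) and (5.3) give $H(H/N)^3\le C_A\int_E\psi\rho\,dx$. ∎

### 5.2. Zeros outside the bands

**Proposition 5.3.** *$\min\{N,S_N\}\le C_A(1+Q_{AN})$.*

*Proof.* Let $Q\ge1$ denote the right side in Lemma 5.2. We may assume $Q<N$, and we show that $S_N\le CQ$.

The assumption $|f|\le e^N$ in that lemma is now automatic. Otherwise we could scale $f$ down until $\max_E|f|=e^N$, and obtain $N\le Q$.

Put $\delta=\sqrt{Q/N}\in[N^{-1/2},1)$. For every real $f$ with real zeros, $\deg f\le N$ and $\|f\|\le1$, the lemma gives $\log|f|\le N\sqrt\delta$ on $E$. The Bernstein–Walsh inequality for the nearest band then gives
$$\log|f(z)|\le CN\gamma(\delta+\operatorname{dist}(z,E)),\qquad z\in\mathbb C.\tag{5.4}$$

*Step 1: $R=\|J_{N+1}\|$ satisfies $R^2\le CQ$.* Let $\xi=\pm R$ be a zero of $p_{N+1}$. Let $f$ be $p_{N+1}/(y-\xi)$, normalized so that $\|f\|=1$. Then $\xi=\int yf^2d\sigma$.

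Suppose $R^2/Q$ exceeds a large constant. Each interval $\pm[u,1.1u]$ with $u\ge R/2$ has $\rho$-measure greater than $Q$, so it contains a point $x$ with $h_{AN}(x)=0$. The interval lies in $I(x,d(x))$, so its $\sigma$-mass is at most $2u^{1-AN/3}$. By (5.4), $|f|\le u^{CN}$ on it.

Summing over $u=1.1^iR/2$, we get $\int_{|y|\ge R/2}|y|f^2d\sigma\le1$ for large $A$. Then $R\le R/2+1$, a contradiction.

In particular $a_N\le C\sqrt Q$. By Lemma 5.2 the integral in $S_N$ is at most $CQ$. It remains to bound $\operatorname{tr}\Phi(J_N)$.

*Step 2: a rough count of zeros.* The matrix $z-J_N$ sends the vector $(p_0,\dots,p_{N-1})(z)$ to $(0,\dots,0,a_Np_N(z))$. Hence, for $\deg q<N$ and $\operatorname{Im}z>0$,
$$|q(z)|\le\frac{a_N}{\operatorname{Im}z}\,|p_N(z)|\,\|q\|.\tag{5.5}$$

Let $\ell\ge\delta$, let $x$ be real with $\operatorname{dist}(x,E)\le\ell$, and put $\Gamma=N\gamma(\ell)\ge N^{3/4}/2$. Then $a_N/\ell\le CN\le e^{C\Gamma}$. So (5.5) with $q=1$ gives $|p_N(x+i\ell)|\ge e^{-C\Gamma}$. By (5.4) and Jensen's formula, $p_N$ has at most $C\Gamma$ zeros in $[x-\ell,x+\ell]$.

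Take $x\in\partial E$ and $\ell=2\delta$. We find that the zeros in $E_{2\delta}$ contribute at most $CN\delta^2=CQ$ to $\operatorname{tr}\Phi(J_N)$.

*Step 3: the precise count.* Let $x\notin E$ and $d=d(x)\ge\delta$. Put $I=I(x,d)$, $\Gamma=N\gamma(d)$ and $k=h_{AN}(x)$. We claim that $I(x,d/2)$ contains at most $4k+1$ zeros of $p_N$.

Otherwise let $P_1$ be $I$-monic with $4k+2$ of these zeros. By Step 2, $k\le C\Gamma$. Take $P$ from Lemma 3.1(b) with $\varepsilon=e^{-A\Gamma}$, and put $q=p_NP/P_1$.

Then $\deg q\le N-2$, and $q$ vanishes at all zeros of $p_N$ outside $I(x,d/2)$. Quadrature gives $\int(y-x)^2q^2d\sigma\le(d/4)^2\|q\|^2$. Hence $\int_Iq^2d\sigma\ge\frac34\|q\|^2$.

On the circle $|z-x|=d$ we have $|P_1|\ge(3/4)^{4k+2}$. By (5.4) and the maximum principle, $|p_N/P_1|\le e^{C\Gamma}$ on $I$. Therefore
$$\|q\|^2\le e^{C\Gamma}e^{-A\Gamma}(d+256^k)\le e^{(C'-A)\Gamma},$$
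with $C'$ independent of $A$.

At $z=x+id$, however, $|P(z)/P_1(z)|\ge2^{-4k-2}$. So (5.5) gives $\|q\|\ge e^{-C\Gamma}$. For large $A$ this is a contradiction, and the claim follows.

A zero $\xi\notin E_{2\delta}$ lies in $I(x,d(x)/2)$ whenever $|x-\xi|\le d(\xi)/5$. These points $x$ form a set of $\rho$-measure at least $c\Phi(\xi)$, and they satisfy $d(x)\ge\delta$ and $|x|\le2R+C$. Thus
$$\sum_{\xi\notin E_{2\delta}}\Phi(\xi)\le C\int_{|x|\le2R+C}(4h_{AN}+1)\,\rho\,dx\le CQ.\qquad∎$$

## 6. Proof of the main Theorem 1.3 and its consequences

### 6.1. Proofs

*Proof of Theorem 1.3.* Fix $A$ large enough for Propositions 4.3 and 5.3. Then replace $1+S$ by $1+D$, using Proposition 2.1. ∎

*Proof of Corollary 1.4.* Parts (b) and (c) are immediate: once the right side of an inequality in Theorem 1.3 is $o(N)$, the truncation at $N$ has no effect for large $N$.

For (a), we first find one sequence $\alpha$ with $\sum_{n<N}e_n(\alpha)\le C(1+D_N)$ for all $N$. If $D_N$ is bounded, take a limit point of minimizers. Otherwise put $D_0=0$ and $N_{-1}=0$, and let $N_i$ be the largest $N$ with $D_N\le2^i$. For $N_{i-1}\le n<N_i$ take $\alpha_n$ from a minimizer for $D_{N_i}$. Each junction costs at most $g$, so the sum over $n<N_i$ is at most $C2^i$, as required.

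Summation by parts now shows that the coefficient condition in (a) is equivalent to $\sum N^{-1-s}D_N<\infty$. If this holds, then $D_N=o(N^s)$ by monotonicity. So $Q_N\le C(1+D_{AN})$ for large $N$, and $\sum N^{-1-s}Q_N<\infty$.

Conversely, the latter condition gives $\sum N^{-1-s}\min\{N,D_N\}<\infty$. By monotonicity $\min\{N,D_N\}=o(N^s)$. So this minimum equals $D_N$ for large $N$. ∎

*Proof of Corollary 1.5.* Off $E$, $h_N(x)$ is at most the number of points $x_k$ in $I(x,d(x))$. So this part of $Q_N$ is bounded. Let $u_N$ be the logarithm in the definition of $B_N$. By Corollary 1.4(b) it suffices to compare $B_N$ with $Q_N$.

Suppose $x\in E$ and $h_N(x)=k\ge1$, with corresponding interval $I$ and set $F$. Then $|I|\ge k/N^2$ and $|F|<\frac45|I|$. Put $M=20N^2$. The points $y$ with $I(y,1/M)\subset I\setminus F$ form a set of length at least
$$|I|/5-(k+1)/M\ge|I|/10.$$
The integral of $M\sigma(I(y,1/M))$ over this set is at most $5^{-k}|I|$. So $u_M\ge k-3$ on at least half of it. The covering principle shows that $Q_N=O(1+B_{20N^2})$.

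Conversely, assume $Q_N=O(\log^pN)$. Let $N$ be large and $M=N^4$. Suppose $x\in E$ and $u_N(x)\ge t$, where $t_0\le t\le N^2$ and $t_0$ is a large constant. Put $I=I(x,1/N)$. One half of $I$ lies in $E$; let $Y$ be its middle third.

Since $\sigma(I)\le e^{-t}/N$, we have $(\sigma|_I)^*\le Ce^{-t}$ on at least half of $Y$. At such a point $y$, with $k=\lfloor t/2\rfloor$, we have $k\le M\sqrt{d(y)}$ and $I(y,k\sqrt{d(y)}/M)\subset I$. Taking $F=\varnothing$ gives $h_M(y)\ge k$. These points have $\rho$-measure at least $c\rho(I\cap E)\ge cN^{-3/2}$.

The value $t=N^2$ would give $Q_M\ge c\sqrt N$. So $u_N<N^2$ on $E$ for large $N$, and the covering principle yields $B_N\le C(1+Q_{N^4})$. ∎

### 6.2. Two examples

**Example 6.1 (pure point measures).** Following a construction on the circle in [BKS2], take $0<s<1$ and the probability measure
$$\sigma=\mathrm{const}\sum_{l\ge1}e^{-2^{sl}}\sum_{y\in E\cap2^{-l}\mathbb Z}\delta_y .$$
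Then $D_N\asymp N^s$ for large $N$. Constants in this example may depend on $s$.

Indeed, $h_N=0$ off $E$. If $h_N(x)=k\ge1$, then $I\setminus F$ contains an interval of length $\sqrt d/(10N)$. That interval contains an atom of mass at least $\exp(-C(N/\sqrt d)^s)$. Hence $k\le C(N/\sqrt d)^s$.

In the other direction, let $d(x)\ge c$ and $k=\lfloor c'N^s\rfloor$ with $c'$ small. Take $F=I\cap2^{-l}\mathbb Z$, where $2\sqrt d/N\le2^{-l}<4\sqrt d/N$. For large $N$ this set has at most $k$ points and $\sigma(I\setminus F)\le e^{-cN^s}$. So $h_N(x)\ge k$. Thus $Q_N\asymp N^s$, and Theorem 1.3 applies.

**Example 6.2 (the logarithm in $G$ is needed).** Adding mass on $E$ does not increase $Q_N$. The normalization $\sigma(\mathbb R)=1$ affects only the constants in our proofs, so the classes in Corollary 1.4 are stable under this operation. For $E=[-2,2]$ and $0<s\le1$, the class
$$\sum n^{-s}\big((a_n-1)^2+b_n^2\big)<\infty\tag{6.1}$$
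is not.

Take $b_n=0$ and $a_n=1$, except that $a_{2^j}=\varepsilon_j\in(0,2^{-j})$. Then (6.1) holds. Let $\nu_j$ be the uniform probability measure on $(0,1]\cap2^{-j}\mathbb Z$, and put $\tilde\sigma=\sigma+\sum_j\varepsilon_j\nu_{j+1}$.

Fix $\varepsilon_1,\dots,\varepsilon_{j-1}$, where $j\ge2$, and let $\sum_{i\ge j}\varepsilon_i\to0$. Then $\tilde\sigma$ tends weakly to a measure with $M_j\le2^{j+1}$ atoms, at least $2^j$ of them in $(0,1]$. The zeros of the $M_j$-th orthogonal polynomial of $\tilde\sigma$ tend to these atoms. So if $\varepsilon_j$ decreases fast enough, at least half of these zeros lie in $[0,3/2]$ for every $j\ge2$.

If $\tilde\sigma$ satisfied (6.1), its $N$-th truncation would differ from the free one by $o(\sqrt N)$ in Hilbert–Schmidt norm. By the Hoffman–Wielandt inequality its zeros would have the arcsine limit distribution, which gives $[0,3/2]$ mass less than $1/2$. Hence $\tilde\sigma$ does not satisfy (6.1).
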